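\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Var}{Var}

\title{A Converse to Chebyshev Moment Matching for Matrix Streams, with Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask what an algorithm can learn about the eigenvalue distribution of an $n\times n$ symmetric matrix that it reads in a few passes and cannot store. We prove that it learns \emph{only low-degree moments}. If two distributions share their first $k$ Chebyshev moments, then deciding in $p$ passes over a turnstile stream which of them is $\zeta$-close to the spectrum takes $n^{2-O(p/k)}/\mathrm{poly}(k/\zeta)$ bits. This holds for every such pair and for arbitrary algorithms. We give three applications of the result and its proof:
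\begin{enumerate}
\item Estimating the spectral density to Wasserstein error $\e$ in $p\le 1/\e$ passes has space complexity $n^{2-\Theta(p\e)}$, up to $\mathrm{poly}(1/\e,\log n)$ factors. So the $O(1/\e)$ passes used by Chebyshev moment matching are optimal even with $n^{1.99}$ bits of memory, for all $\e\ge n^{-c}$.
\item For every $q>0$ that is not an even integer, approximating the Schatten-$q$ norm within a factor $\alpha$ in $p$ passes takes $n^2/\mathrm{poly}(\alpha,p,\log n)$ bits. A nearly quadratic bound was known only for one pass [Yang, 2026]. We show that it persists for $n^{o(1)}$ passes.
\item With truly subquadratic memory, the number of passes needed to estimate a spectral sum $\frac1n\tr f(A)$ is governed by the degree needed to approximate $f$ by a polynomial.
\end{enumerate}
The proof rests on a nearly quadratic round--communication tradeoff for multiplying orthogonal matrices.
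\end{abstract}

\section{Introduction}
Moments are the standard way to study the spectrum of a matrix that is too large to diagonalize. Let $A\in\R^{n\times n}$ be symmetric with $\|A\|_2\le1$. Its \emph{spectral density} $\mu_A$ is the uniform distribution on its eigenvalues. The Chebyshev moments of $\mu_A$ are the traces $\frac1n\tr T_j(A)$, which can be estimated by repeatedly multiplying a random vector by $A$. The first $k$ of them determine $\mu_A$ to within $O(1/k)$ in the Wasserstein distance $W_1$ \cite{KV17,CTU21,BKM22}.

Musco, Musco, Rosenblatt and Singh \cite{MMRS24} sharpened the noise tolerance of this method. They deduced that $\tilde O(1/\e)$ matrix-vector products give error $\e$ for every $n$, and they showed that $\Omega(1/\e)$ products are necessary (see also \cite{MMSUW26}). Moment methods are likewise optimal for graphs under local queries \cite{JMSS23,PWYY26,LLY26}. All of these lower bounds restrict how the algorithm accesses the matrix. They leave open whether an algorithm that sees every entry can extract something better than moments.

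\subsection{Moment matching in a data stream}
The streaming model makes this question precise. The algorithm reads the whole matrix $p$ times and may compute anything it likes, but it retains only $S$ bits. A matrix-vector product costs one pass, so the algorithm of \cite{MMRS24} runs in $O(1/\e)$ passes with $\tilde O(n+1/\e^2)$ bits. At the other extreme, one pass suffices with $\tilde O(n^2)$ bits.

Little was known in between. For constant accuracy, the multi-pass lower bounds that we know of for functions of the spectral density use sparse matrices \cite{AKSY20,AN21}, so they cannot exceed $\tilde O(n)$ bits. Yang \cite{Yan26} recently proved a nearly quadratic bound for Schatten norms in a single pass. These results do not exclude a two-pass algorithm that estimates $\mu_A$ to any constant accuracy with $\tilde O(n)$ bits.

\subsection{Our contributions}
We show that subquadratic memory gives access to $O(p)$ moments of the spectral density and essentially nothing else. In a \emph{turnstile} stream, $A$ is the sum of a sequence of updates to its entries. Section~\ref{sec:prelim} gives the details of the model.

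\begin{theorem}\label{thm:main}
Let $\mu$ and $\nu$ be distributions on $[-1,1]$ whose first $k\ge1$ Chebyshev moments agree, and let $\zeta\in(0,1)$. Suppose a $p$-pass turnstile algorithm for symmetric $n\times n$ matrices with $\|A\|_2\le 1$ accepts with probability at least $2/3$ when $W_1(\mu_A,\mu)\le\zeta$, and with probability at most $1/3$ when $W_1(\mu_A,\nu)\le\zeta$. Then its memory satisfies
\[
S\ \ge\ 10^{-7}\,(\zeta/k)^8\; n^{2-180p/k}.
\]
\end{theorem}

The form of the exponent is correct. Section~\ref{sec:alg} shows how to estimate $k$ moments in $p\le k$ passes with $\tilde O(k\,n^{2-\Omega(p/k)})$ bits. We have not optimized the constants or the polynomial prefactor.

The proof has two parts. The first is a communication bound. Suppose $k$ players hold random $N\times N$ orthogonal matrices $U_1,\dots,U_k$. We show that if there are far fewer than $k$ rounds, then even messages of nearly $N^2$ bits leave the output almost uncorrelated with $\tr(U_k\cdots U_1)$. The second part converts this single correlation bound into a statement about all spectra. After randomizing the input, the acceptance probability of a streaming algorithm is a smooth function of the eigenvalues. Hiding the $U_i$ in a block tridiagonal matrix shows that the order-$k$ divided differences of its gradient are tiny. Any such function is nearly constant on the spectra that have $k$ prescribed moments.

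Several ideas come from earlier work. The product problem is a continuous analogue of pointer chasing and cycle counting \cite{NW93,VY11,AN21}, and other group product problems are studied in \cite{GV19,AGL23}. We control conditional covariances by revealing extra information, an idea used by Girish, Sinha, Tal and Wu \cite{GSTW23} for protocols and by Eldan \cite{Eld20} for measure decompositions. Montanaro and Shao \cite{MS24} encode a dual witness for polynomial approximation in a tridiagonal matrix to prove query lower bounds, and we use the same kind of matrix. Random rotation, Gaussian smoothing and moment-preserving paths of spectra all appear in \cite{Yan26}. That paper bounds the Fisher information of a fixed linear sketch, whereas our argument does not pass through linear sketches.

\subsection{Applications}

\paragraph{Application 1: Spectral Density Estimation.}
We determine the tradeoff between passes, memory and accuracy, up to the constant in the exponent. The lower bound holds even for \emph{entrywise} streams, which list each entry once.

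\begin{theorem}\label{thm:sde}
There are absolute constants $c,C>0$ such that the following holds for $n\ge2$, $\e\in(0,1)$ and $1\le p\le1/\e$. Let $S^*$ be the least memory of a $p$-pass algorithm that, for every symmetric $A$ with $\|A\|_2\le1$, outputs $\hat\mu$ satisfying $W_1(\hat\mu,\mu_A)\le\e$ with probability at least $2/3$. In both the entrywise and the turnstile model,
\[
c\,\e^6\,n^{2-Cp\e}\ \le\ S^*\ \le\ C\e^{-1}\,n^{2-cp\e}\log n .
\]
\end{theorem}

In particular, fix $\gamma>0$ and let $\e\ge n^{-\gamma/12}$. Any algorithm with $n^{2-\gamma}$ bits then needs $\Omega(\gamma/\e)$ passes, which moment matching attains with $\tilde O(n)$ bits. Assadi and N \cite{AN21} proved a tradeoff of the form $n^{1-\Theta(p/k)}$ for a $k$-cycle counting problem on sparse graphs. Theorem~\ref{thm:sde} is a counterpart at the scale $n^2$ of dense matrices.

\paragraph{Application 2: Schatten Norms.}
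The Schatten-$q$ norm $\|A\|_{S_q}$ is the $\ell_q$ norm of the singular values, and $q=1$ gives the nuclear norm. Its systematic study in sketching began with \cite{LNW14}. For $q$ not an even integer, Li and Woodruff \cite{LW16} proved a nearly linear one-pass lower bound and asked about the quadratic gap for dense matrices. Yang \cite{Yan26} closed that gap for one pass and constant accuracy, with a bound of $n^2/\mathrm{polylog}(n)$ bits. The multi-pass bounds of \cite{BCKLWY18,AKSY20} are at most linear in $n$. Kacham and Woodruff \cite{KW23} treat up to $\log n/\log\log n$ rounds of subquadratically many linear measurements, but for the different task of low-rank recovery.

\begin{theorem}\label{thm:schatten}
For every $q>0$ that is not an even integer, there is a constant $C_q$ such that the following holds for all $n\ge3$, $p\ge1$ and $\alpha\ge2$. Any $p$-pass turnstile algorithm that estimates $\|A\|_{S_q}$ within a factor $\alpha$, with probability at least $2/3$, uses at least
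\[
\frac{n^2}{(\alpha\,p\log n)^{C_q}}\quad\text{bits}.
\]
\end{theorem}

So a constant-factor approximation to the nuclear norm in $n^{1.99}$ bits needs \emph{polynomially many} passes. Even integers must be excluded, because they admit sketches of size $O(n^{2-4/q})$ \cite{LNW14}. A polynomial loss in $\alpha$ is also necessary, because $\tilde O(n^2/\alpha^4)$ bits suffice for $q=1$ \cite{LW17}. Remark~\ref{rem:rows} gives a nearly quadratic bound for matrices that arrive row by row.

\paragraph{Application 3: Spectral Sums.}
Log-determinants, traces of inverses and partition functions are all of the form $\tr f(A)$. Let $\deg_\e(f)$ be the least degree of a polynomial that is within $\e$ of $f$ on $[-1,1]$. If $|f|\le1$, then applying Hutchinson's estimator \cite{Hut90} to such a polynomial estimates $\frac1n\tr f(A)$ to error $\e$ in $\deg_{\e/2}(f)$ passes, storing $O(n+1/\e^2)$ numbers. We prove a converse for every Lipschitz $f$.

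\begin{theorem}\label{thm:sums}
Let $f$ be $\Lambda$-Lipschitz on $[-1,1]$, let $0<\e<\Lambda$, and suppose $d=\deg_{2\e}(f)\ge2$. Any $p$-pass turnstile algorithm that estimates $\frac1n\tr f(A)$ to additive error $\e$ whenever $\|A\|_2\le1$, with probability at least $2/3$, uses at least $10^{-7}(\e/(\Lambda d))^8\,n^{2-360p/d}$ bits.
\end{theorem}

Jackson's theorem gives $d=O(\Lambda/\e)$. Suppose that $|f|\le 1\le\Lambda$ and $\Lambda/\e=n^{o(1)}$. Then for every memory budget from $\tilde O(n)$ to $n^{2-\gamma}$, the optimal number of passes lies between $\Omega(\gamma\deg_{2\e}(f))$ and $\deg_{\e/2}(f)$.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
We write $[k]=\{1,\dots,k\}$, and logarithms are natural. For matrices, $\|\cdot\|_2$ is the spectral norm, $\|\cdot\|_F$ is the Frobenius norm, and $\langle X,Y\rangle=\tr(X^TY)$. The notation $\tilde O$ hides logarithmic factors.

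\paragraph{Streaming Algorithms.}
A turnstile stream consists of at most $n^3$ updates $(i,j,\Delta)$ with $i\le j$. The entry $A_{ij}=A_{ji}$ is the sum of its updates. Each $\Delta$ is a multiple of $n^{-20}$ in $[-n^{20},n^{20}]$, so it has $O(\log n)$ bits. To \emph{round} a real number is to replace it by the nearest such value. An entrywise stream has exactly one update for each position.

An algorithm reads the same stream $p$ times and keeps $S\ge1$ bits between updates. Its output is a function of its final state. It has free access to its position in the stream and to a random string, and its computation is unrestricted. We may assume that it is defined on every stream, including those that violate a promise on $A$.

\paragraph{Wasserstein Distance.}
The distance $W_1(\mu,\nu)$ is the minimum of $\E|x-y|$ over couplings of $\mu$ and $\nu$. It equals the $L^1$ distance between their distribution functions, and also the supremum of $\int f\,d(\mu-\nu)$ over $1$-Lipschitz $f$. By Weyl's inequality, $W_1(\mu_A,\mu_B)\le\|A-B\|_2$.

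\paragraph{Chebyshev Polynomials and Divided Differences.}
The Chebyshev polynomials satisfy $T_j(\cos t)=\cos(jt)$. Agreement of the first $k$ Chebyshev moments is equivalent to agreement of the first $k$ ordinary moments. Our algorithm uses the following recovery guarantee.

\begin{fact}[{\cite[Corollary 2]{MMRS24}}]\label{fact:recover}
Let $\mu$ be a distribution on $[-1,1]$. Given $\hat m_1,\dots,\hat m_k$ with $\sum_{j=1}^kj^{-2}(\hat m_j-\int T_j\,d\mu)^2\le\Gamma^2$, one can compute in $\mathrm{poly}(k)$ time a distribution $\hat\mu$ with $W_1(\hat\mu,\mu)\le c'(1/k+\Gamma)$, where $c'$ is an absolute constant.
\end{fact}

Let $P$ be a polynomial of degree $k+1$ with distinct roots $x_0,\dots,x_k$. Comparing leading coefficients in the Lagrange interpolation formula gives
\begin{equation}\label{eq:dd}
\sum_{j=0}^k\frac{x_j^m}{P'(x_j)}=0\qquad\text{for }0\le m<k.
\end{equation}

\paragraph{Random Matrices.}
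A Haar matrix $V$ in the orthogonal group $O(N)$ has uncorrelated entries of mean $0$ and variance $1/N$. Hence
\begin{equation}\label{eq:haar}
\E\tr V=0,\qquad \E[V\tr V]=I/N,\qquad \E|\tr V|\le1 .
\end{equation}
For a distribution $\pi$ on $O(N)$, let $D(\pi)$ be its relative entropy with respect to Haar measure, and let $M(\pi)=\E_{U\sim\pi}U$. The next inequality is standard up to its constant, and is proved in Appendix~\ref{app:entropy}.

\begin{fact}\label{fact:entropy}
$N\|M(\pi)\|_F^2\le6D(\pi)$.
\end{fact}

\begin{fact}[Gaussian Smoothing]\label{fact:smooth}
Let $h$ be a measurable $[0,1]$-valued function on a Euclidean space, and let $G$ be a standard Gaussian in that space. Then $F(x)=\E\,h(x+\delta G)$ is smooth, and $|F(x+y)-F(x)-\langle\nabla F(x),y\rangle|\le\|y\|^2/\delta^2$.
\end{fact}

Indeed, the second derivative of $F$ along a unit vector $u$ is $\delta^{-2}\E[h(x+\delta G)(\langle G,u\rangle^2-1)]$, which has absolute value at most $2\delta^{-2}$.

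\section{Main Analysis}
The proof of Theorem~\ref{thm:main} uses three lemmas. The first concerns the following game.

\begin{definition}
In a \emph{$(p,S)$-protocol}, players $1,\dots,k$ hold independent Haar matrices $U_1,\dots,U_k\in O(N)$ and share public randomness. In each of $p$ rounds, the players take turns in the order $1,3,5,\dots,2,4,6,\dots$. In a turn, the player writes $S$ bits on a public board, as a function of their matrix, the board and the public randomness. The output $\chi\in\{0,1\}$ is a function of the final board and the public randomness.
\end{definition}

Suppose a stream has $k$ segments of fixed lengths arranged in this order, where segment $i$ depends only on $U_i$ and public randomness. Then a $p$-pass, $S$-bit algorithm yields a $(p,S)$-protocol: each player runs it on their segment and writes down its state.

\begin{lemma}[Hidden Products]\label{lem:product}
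Let $\theta=156\,p^2k^2S/N^2$. If $\theta\le1/2$, then every $(p,S)$-protocol satisfies
\[
\big|\E[\chi\cdot\tr(U_k\cdots U_1)]\big|\le2N\theta^{k/(12p)}.
\]
In particular, the left side is at most $n^{-13}$ whenever $n\ge\max\{N,2\}$ and
\begin{equation}\label{eq:small}
S\le\frac{N^2\,n^{-180p/k}}{312\,p^2k^2}.
\end{equation}
\end{lemma}

The second lemma is a local criterion for a function to depend only on moments. Call $\lambda,\lambda'\in\R^L$ \emph{$k$-matched} if $\sum_i\lambda_i^j=\sum_i(\lambda_i')^j$ for all $j\in[k]$.

\begin{lemma}[From Divided Differences to Moments]\label{lem:path}
Let $\Theta:\R^L\to\R$ be smooth and invariant under permuting coordinates, with $L>k$. Suppose that at every $\lambda=(x_0,\dots,x_{L-1})\in[-1,1]^L$ with $x_0,\dots,x_k$ distinct,
\begin{equation}\label{eq:criterion}
\left|\sum_{j=0}^k\frac{\partial_j\Theta(\lambda)}{P'(x_j)}\right|\le\tau\sum_{j=0}^k\frac1{|P'(x_j)|},\qquad\text{where }P(x)=\prod_{j=0}^k(x-x_j).
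\end{equation}
Then $|\Theta(\lambda)-\Theta(\lambda')|\le2L\tau$ for all $k$-matched $\lambda,\lambda'\in[-1,1]^L$.
\end{lemma}

The third lemma replaces distributions by short lists while keeping their moments exactly matched.

\begin{lemma}[Equal Weights]\label{lem:lists}
Let $\mu,\nu,k,\zeta$ be as in Theorem~\ref{thm:main}. There are $k$-matched $\lambda,\lambda'\in[-1,1]^L$, with $k<L\le63k^2/\zeta$, whose empirical distributions are within $\zeta/2$ of $\mu$ and $\nu$, respectively, in $W_1$.
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:main}}
We first derive the theorem. The lemmas are proved in Section~\ref{sec:product}, Section~\ref{sec:path} and Appendix~\ref{app:lists}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose $S$ is smaller than claimed. Since $S\ge1$, we have $k>90p$ and $n>3000(k/\zeta)^4$. Take $L$ from Lemma~\ref{lem:lists}, and let $N=\lfloor n/L\rfloor\ge\zeta n/(126k^2)$. Then \eqref{eq:small} holds, because $312\cdot126^2<10^7$. Set $\delta=n^{-3}$ and $\rho=n^{-10}$.

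\paragraph{Symmetrizing the algorithm.}
Given symmetric $n\times n$ matrices $Y_1,\dots,Y_k$, we form a random stream. Draw symmetric $R_1,\dots,R_{k-1}$ whose entries on and above the diagonal are independent and uniform in $[-n^{16},n^{16}]$. Let
\[
Z_i=Y_i+R_i\quad(i<k),\qquad Z_k=Y_k-\sum_{i<k}R_i.
\]
Segment $i$ lists the rounded entries of $Z_i$, and the segments appear in the order $1,3,\dots,2,4,\dots$. Let $\Phi(Y_1,\dots,Y_k)$ be the probability that the algorithm accepts this stream, and let $\Phi_0(Y)=\Phi(0,\dots,0,Y)$. If all entries of $Y_1,\dots,Y_{k-1}$ lie in $[-1,1]$, then
\begin{equation}\label{eq:mask}
\Big|\Phi(Y_1,\dots,Y_k)-\Phi_0\Big(\sum_iY_i\Big)\Big|\le n^{-13}.
\end{equation}
To see this, note that $Z_k=\sum_iY_i-\sum_{i<k}Z_i$ in both experiments. The two laws of $(Z_1,\dots,Z_{k-1})$ differ by shifting at most $n^3$ independent uniform variables by at most $1$ each, and each shift costs at most $n^{-16}$ in total variation.

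Let $Q$ be Haar in $O(n)$. Let $G$ be an independent standard Gaussian in the space of symmetric matrices with the Frobenius inner product. Define
\[
F(X)=\E\,\Phi_0\big(Q(X+\delta G)Q^T\big),\qquad \Theta(\lambda)=F(D_\lambda),\qquad D_\lambda=(\diag(\lambda)\otimes I_N)\oplus0_{n-LN}.
\]
Fact~\ref{fact:smooth} applies to $F$, and $F$ is invariant under orthogonal conjugation. So $\Theta$ is smooth and invariant under permutations. We will verify \eqref{eq:criterion} with $\tau=2n^{-2}$.

\paragraph{A divided difference is a corner derivative.}
Fix $\lambda$ and $P$ as in \eqref{eq:criterion}. Let $z=\sum_{j=0}^k1/|P'(x_j)|$ and $\Sigma=\diag(x_0,\dots,x_k)$. Define unit vectors $u,v\in\R^{k+1}$ by
\[
u_j=(z|P'(x_j)|)^{-1/2},\qquad v_j=\sgn(P'(x_j))\,u_j.
\]
The vectors $u,\Sigma u,\dots,\Sigma^ku$ are linearly independent. By \eqref{eq:dd}, $v$ is orthogonal to the first $k$ of them. Gram--Schmidt, with a suitable choice of the last sign, therefore gives an orthogonal matrix $O$ with first column $u$ and last column $v$. As in the Lanczos method, $J=O^T\Sigma O$ is tridiagonal. We index its rows by $0,\dots,k$, and note that $\|J\|_2\le1$.

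The matrix $J+t(e_0e_k^T+e_ke_0^T)$ is conjugate to $\Sigma+t(uv^T+vu^T)$. The $x_j$ are distinct, so its eigenvalues are
\[
x_j+2tu_jv_j+O(t^2)=x_j+\frac{2t}{zP'(x_j)}+O(t^2).
\]
Write $D_\lambda=(\Sigma\otimes I_N)\oplus D'$. For $V\in\R^{N\times N}$, set
\[
X=(J\otimes I_N)\oplus D',\qquad E_V=(e_0e_k^T\otimes V+e_ke_0^T\otimes V^T)\oplus0 .
\]
Differentiating $F(X+tE_I)$ at $t=0$ gives
\begin{equation}\label{eq:corner}
\langle\nabla F(X),E_I\rangle=\frac2z\sum_{j=0}^k\frac{\partial_j\Theta(\lambda)}{P'(x_j)}.
\end{equation}

\paragraph{The corner derivative is small.}
Let $U_1,\dots,U_k$ be the players' matrices. Put $V_0=I$, $V_i=U_i\cdots U_1$ and $V=V_k$, so that $V$ is Haar. Conjugate $X+\rho E_V$ by $V_0\oplus\dots\oplus V_k\oplus I$. The diagonal blocks do not change. Block $(i,i-1)$ becomes $J_{i,i-1}V_iV_{i-1}^T=J_{i,i-1}U_i$, and block $(0,k)$ becomes $\rho VV_k^T=\rho I$. The result is thus
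\[
H_0+H_1+\dots+H_k,
\]
where $H_0$ is fixed and, for $i\ge1$, $H_i$ consists of blocks $(i,i-1)$ and $(i-1,i)$. Each such $H_i$ depends only on $U_i$ and has $\|H_i\|_2\le1$.

The players draw $Q$, $G$ and the $R_i$ publicly. They run the algorithm on the stream formed from
\[
Y_i=QH_iQ^T\quad(i<k),\qquad Y_k=Q(H_0+H_k+\delta G)Q^T.
\]
This is a $(p,S)$-protocol. By \eqref{eq:mask} and the invariance of $F$, its acceptance probability given the $U_i$ is within $n^{-13}$ of $F(X+\rho E_V)$. Lemma~\ref{lem:product} and \eqref{eq:haar} then give
\[
\big|\E[F(X+\rho E_V)\tr V]\big|\le2n^{-13}.
\]
By Fact~\ref{fact:smooth}, $F(X+\rho E_V)$ is within $2N\rho^2/\delta^2\le2n^{-13}$ of $F(X)+\rho\langle\nabla F(X),E_V\rangle$. By \eqref{eq:haar}, we have $\E\tr V=0$ and $\E[E_V\tr V]=E_I/N$. Hence
\[
\frac\rho N\,|\langle\nabla F(X),E_I\rangle|\le4n^{-13}.
\]
Together with \eqref{eq:corner}, this proves \eqref{eq:criterion} with $\tau=2n^{-2}$.

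\paragraph{Conclusion.}
Let $\lambda,\lambda'$ be the lists from Lemma~\ref{lem:lists}, multiplied by $1-1/n$. They remain $k$-matched, so Lemma~\ref{lem:path} gives $|\Theta(\lambda)-\Theta(\lambda')|\le4L/n^2\le4/n$.

On the other hand, $\|G\|_F\le10n$ with probability at least $0.99$, by Markov's inequality. On this event, the stream that defines $\Theta(\lambda)$ sums to a matrix $A$ with
\[
\|A-QD_\lambda Q^T\|_2\le10n^{-2}+kn\cdot n^{-20}\le1/n.
\]
So $\|A\|_2\le1$. Adding the errors from padding, scaling and noise gives $W_1(\mu_A,\mu)\le\zeta/2+(L+2)/n\le\zeta$. Thus $\Theta(\lambda)\ge0.66$. In the same way, $\Theta(\lambda')\le0.35$. This is a contradiction.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:product}}\label{sec:product}
We track how much the board reveals about the product over each interval of players. A player can extend a known interval by one step, or join two known intervals. Starting a new interval costs a factor of about $S/N^2$. With few rounds, $\Omega(k/p)$ intervals must be started.

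\begin{proof}[Proof of Lemma~\ref{lem:product}]
By averaging, we may fix the public randomness. We will let the players write extra bits, which the original protocol ignores. Every bit written by player $i$ will depend only on $U_i$, the board and fresh private coins. So the probability of any board, given the inputs, is a product with one factor for each player. Given the board, the matrices are therefore independent, with laws $\pi_1,\dots,\pi_k$ of bounded density. A turn of player $i$ changes only $\pi_i$.

Write $M_i=M(\pi_i)$, so that $\|M_i\|_2\le1$. By Fact~\ref{fact:entropy},
\begin{equation}\label{eq:psi}
\Psi_i:=12D(\pi_i)-N\|M_i\|_F^2\ \ge\ N\|M_i\|_F^2 .
\end{equation}
Initially $M_i=0$ and $\Psi_i=0$. When player $i$ writes $S$ bits, the expected increase in $D(\pi_i)$ is the mutual information between the message and $U_i$ given the board, which is at most $S$. By convexity, $\|M_i\|_F^2$ does not decrease in expectation. So $\Psi_i$ increases by at most $12S$ in expectation.

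\paragraph{Controlling covariances.}
Call $\pi_i$ \emph{clean} if
\begin{equation}\label{eq:clean}
\Var_{U\sim\pi_i}\langle B,U\rangle\le\frac{13}N\|B\|_F^2\qquad\text{for all }B\in\R^{N\times N}.
\end{equation}
Haar measure is clean. Suppose that $\pi_i$ is not clean after a message. As a function of the board, choose $B$ with $\|B\|_F=1$ and variance $v>13/N$, and define
\[
h(U)=\frac{\langle B,U-M_i\rangle}{2\sqrt N}\in[-1,1].
\]
Player $i$ writes a sign that equals $\pm1$ with probability $(1\pm h(U_i))/2$. Given the board, this sign is uniform, and the new law is $(1\pm h)\pi_i$. The expected increase in $D(\pi_i)$ is
\[
\tfrac12\E_{\pi_i}\big[(1+h)\log(1+h)+(1-h)\log(1-h)\big]\le\E_{\pi_i}h^2=\frac v{4N}.
\]
The new mean is $M_i\pm\E_{\pi_i}[hU]$, and $\langle B,\E_{\pi_i}[hU]\rangle=v/(2\sqrt N)$. So the expected increase in $\|M_i\|_F^2$ is at least $v^2/(4N)$. The expected change in $\Psi_i$ is thus at most
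\[
\frac v{4N}(12-Nv)\le-\frac{13}{4N^2}.
\]
The player repeats this step until $\pi_i$ is clean. Since $\Psi_i\ge0$, the expected number of repetitions is finite. By Fatou's lemma, the repetitions do not increase $\Psi_i$ in expectation. We count these extra bits as part of the turn. Now all laws are clean between turns, and a full turn of player $i$ increases $\Psi_i$ by at most $12S$ in expectation.

\paragraph{A recursion over sets of players.}
For an interval $I=\{a,\dots,b\}$, let $\phi(I)=\frac1N\|M_b\cdots M_a\|_F^2$. Define
\[
w(I)=\phi(I)\ \text{ if }|I|\ge2,\qquad w(\{i\})=\Psi_i/N^2.
\]
By \eqref{eq:psi}, $\phi(I)\le w(I)$ for every interval. For $T\subseteq[k]$, call the maximal intervals contained in $T$ its \emph{runs}. Let $w(T)$ be the product of $w(I)$ over the runs of $T$, with $w(\emptyset)=1$.

Consider a turn of player $i$. Use primes for values after the turn, and condition on the board before it. If $i\notin T$, then $w'(T)=w(T)$. Otherwise let $I=\{a,\dots,b\}$ be the run that contains $i$. We claim that
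\begin{equation}\label{eq:rec}
\E\,w'(T)\le\begin{cases}
w(T)+(12S/N^2)\,w(T\setminus\{i\})&\text{if }I=\{i\}\quad\text{(isolated)},\\
w(T\setminus\{i\})&\text{if }|I|\ge2\text{ and }i\in\{a,b\}\quad\text{(endpoint)},\\
w(T)+13\,w(T\setminus\{i\})&\text{if }a<i<b\quad\text{(interior)}.
\end{cases}
\end{equation}
Only the factor $w(I)$ changes. The isolated case is our bound on the increase in $\Psi_i$. In the endpoint case, $\|M_i'\|_2\le1$ gives $\phi'(I)\le\phi(I\setminus\{i\})\le w(I\setminus\{i\})$.

In the interior case, let $X=M_b\cdots M_{i+1}$ and $Y=M_{i-1}\cdots M_a$. The matrix $M_i'$ is the conditional expectation of $U_i$ given the new board. Hence
\begin{align*}
\E\|XM_i'Y\|_F^2&\le\E\|XU_iY\|_F^2=\|XM_iY\|_F^2+\sum_{r,s}\Var\big((XU_iY)_{rs}\big)\\
&\le\|XM_iY\|_F^2+\frac{13}N\|X\|_F^2\|Y\|_F^2 .
\end{align*}
The last step applies \eqref{eq:clean} to the outer product of row $r$ of $X$ and column $s$ of $Y$. Dividing by $N$ and using $\phi\le w$ proves \eqref{eq:rec}.

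\paragraph{Solving the recursion.}
Start with $T=[k]$ at the end of the protocol, and apply \eqref{eq:rec} backwards through all $pk$ turns. Each resulting term corresponds to a \emph{history} of deletions from $T$. At its turn, an endpoint must be deleted, and an isolated or interior element may be deleted. At time zero, $w(T)=0$ unless $T=\emptyset$. So only histories that delete all $k$ elements contribute.

Consider such a history with $m$ isolated deletions. An interior deletion adds a run, an isolated deletion removes one, and an endpoint deletion preserves their number. The number of runs starts at one and ends at zero. So there are exactly $m-1$ interior deletions, and there are never more than $m$ runs. The history contributes $13^{m-1}(12S/N^2)^m$. It is determined by the $2m-1$ turns at which its optional deletions occur, so there are at most $(pk)^{2m-1}$ such histories. Their total contribution is at most $\theta^m$.

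It remains to bound $m$ from below. Split each round into an odd phase and an even phase. No two elements deleted in one phase are adjacent. So an element deleted as an endpoint was already an endpoint when the history entered that phase. Each of the $2p$ phases therefore has at most $2m$ endpoint deletions, and
\[
k\le(2m-1)+4pm\le6pm .
\]
At the end of the protocol, we thus have $\E\,\phi([k])\le\sum_{m\ge k/(6p)}\theta^m\le2\theta^{k/(6p)}$. By conditional independence and Cauchy--Schwarz,
\[
\big|\E[\chi\tr(U_k\cdots U_1)]\big|\le\E|\tr(M_k\cdots M_1)|\le N\sqrt{\E\,\phi([k])}\le2N\theta^{k/(12p)}.
\]
Finally, \eqref{eq:small} says that $\theta\le\frac12n^{-180p/k}$. The bound is then at most $2Nn^{-15}\le n^{-13}$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:path}}\label{sec:path}
\begin{proof}[Proof of Lemma~\ref{lem:path}]
View $\lambda$ and $\lambda'$ as multisets, and suppose they differ. We describe a move of $\lambda$ within $[-1,1]^L$ that preserves its first $k$ power sums, changes $\Theta$ by at most $2\tau$, and increases the number of entries shared with $\lambda'$. At most $L$ moves then transform $\lambda$ into $\lambda'$.

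Set aside the shared entries, counted with multiplicity. Let $a_1\le\dots\le a_m$ and $b_1\le\dots\le b_m$ be the remaining entries of $\lambda$ and $\lambda'$, so that no $a_i$ equals any $b_j$. Let $I_i$ be the open interval with endpoints $a_i$ and $b_i$, and let $s_i=\sgn(b_i-a_i)$. If $i<j$ and $s_i\ne s_j$, then $I_i$ lies to the left of $I_j$. This follows from $b_i\le b_j$ when $s_i=1$, and from $a_i\le a_j$ when $s_i=-1$.

We claim that $s_1,\dots,s_m$ changes sign at least $k$ times. If not, place a root at $\sup I_i$ for each $i$ with $s_i\ne s_{i+1}$. This gives a polynomial $r$ of degree less than $k$ that has sign $s_i$ on every $I_i$. Then $\sum_i\int_{a_i}^{b_i}r>0$. But an antiderivative of $r$ has degree at most $k$, so this sum is zero for $k$-matched lists.

Choose indices $i_0<\dots<i_k$ with alternating signs, and let $P(x)=\prod_{j=0}^k(x-a_{i_j})$. The intervals $I_{i_0},\dots,I_{i_k}$ are disjoint and ordered from left to right. On $I_{i_j}$, the sign of $P$ is $(-1)^{k-j}s_{i_j}$, which does not depend on $j$. Replacing $P$ by $-P$ if necessary, we assume it is positive. No $b_{i_j}$ is a root of $P$, so $t^*=\min_jP(b_{i_j})>0$.

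For $0<t<t^*$, the polynomial $P-t$ has a root $x_j(t)$ in each $I_{i_j}$, by the intermediate value theorem. These are all of its roots, so they are simple. Each $x_j(t)$ is then smooth and monotone, with derivative $1/P'(x_j(t))$. At $t=0$ and $t=t^*$, their limits are the roots of $P$ and of $P-t^*$.

Move the chosen entries of $\lambda$ along these curves. Only the constant coefficient of $P-t$ changes, so by Newton's identities the first $k$ power sums are preserved. By \eqref{eq:criterion}, the change in $\Theta$ is at most
\[
\tau\sum_{j=0}^k\int_0^{t^*}|x_j'(t)|\,dt\le\tau\sum_{j=0}^k|I_{i_j}|\le2\tau .
\]
At $t=t^*$, one of the roots equals some $b_{i_j}$. This is a new shared entry.
\end{proof}

\section{Spectral Density Estimation}
This section proves Theorem~\ref{thm:sde}. Every entrywise stream is a turnstile stream, so it suffices to give an entrywise lower bound and a turnstile algorithm.

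\subsection{Lower bound}
The masks $R_i$ from the proof of Theorem~\ref{thm:main} cannot be used in an entrywise stream. We instead apply Lemma~\ref{lem:product} to a cycle of orthogonal blocks, whose spectrum is supported on either the extrema or the zeros of $T_k$.

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:sde}]
Suppose $1\le S<c\,\e^6n^{2-3600p\e}$ for a small constant $c$. Then $p\e<1/1800$ and $n>c^{-1/2}\e^{-3}$. Let $k=\lfloor1/(10\e)\rfloor$ and $N=\lfloor n/(4k)\rfloor$. We have $k\ge1/(20\e)>p$ and $N\ge n/(8k)$, so \eqref{eq:small} holds. Again set $\delta=n^{-3}$ and $\rho=n^{-10}$.

\paragraph{The instances.}
For $2N\times2N$ matrices $B_1,\dots,B_{2k}$, let $\Pi$ be the block matrix with $B_i$ in position $(i+1,i)$, with indices modulo $2k$, and zeros elsewhere. Let $A=(\Pi+\Pi^T)/4$, padded with zeros to size $n$.

Suppose the $B_i$ are orthogonal and $B_{2k}\cdots B_1=\pm I$. Conjugating by the partial products shows that the eigenvalues of $\Pi$ are the $2k$-th roots of $\pm1$, each with multiplicity $2N$. For the product $I$, the spectral density of $(\Pi+\Pi^T)/2$ has mass $1/k$ at $\cos(j\pi/k)$ for $0<j<k$, and mass $1/(2k)$ at each of $\pm1$. For the product $-I$, it has mass $1/k$ at $\cos((2j-1)\pi/(2k))$ for $j\in[k]$. These points interlace, so the distribution functions differ by $1/(2k)$ almost everywhere on $[-1,1]$. After scaling and padding, the two spectral densities of $A$ are at distance at least $1/(4k)\ge2.5\e$.

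For any $X\in\R^{2N\times2N}$, define $F(X)$ as follows. Draw independent Haar $B_1,\dots,B_{2k-1}$, and set $B_{2k}=X(B_{2k-1}\cdots B_1)^T$. Add independent Gaussian noise of variance $\delta^2$ to every entry of every $B_i$. Then form $A$ and round its entries. For $i\in[k]$, segment $i$ lists the entries that come from $B_i$ and $B_{2k+1-i}$. The remaining entries are zero and go in segment $1$. Let $F(X)$ be the probability that the algorithm, run on the segments in the order $1,3,\dots,2,4,\dots$, outputs a distribution closer to the spectral density for $I$ than to the one for $-I$.

With probability at least $0.99$, noise and rounding change $A$ by at most $1/n$ in spectral norm. Since $2(\e+1/n)<2.5\e$, correctness gives $F(I)-F(-I)\ge0.3$. Also, Fact~\ref{fact:smooth} applies to $F$, because adding noise to $B_{2k}$ is equivalent in law to adding it to $X$.

\paragraph{Rotating $I$ to $-I$.}
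For $V\in O(N)$ and $t\in\R$, let
\[
\hat V=\begin{pmatrix}I&0\\0&V\end{pmatrix},\qquad K_V=\begin{pmatrix}0&-V\\V^T&0\end{pmatrix},\qquad R_t=\cos t\cdot I+\sin t\cdot K_I .
\]
Then $R_t$ is orthogonal, $\frac d{dt}R_t=R_tK_I$, and $\hat V^TK_I\hat V=K_V$.

Fix $t$. Player $i$ sets $B_i=\hat U_i$ and $B_{2k+1-i}=\hat U_i^T$. Player $k$ then multiplies $B_{k+1}$ on the right by $R_\rho$, and player $1$ multiplies $B_{2k}$ on the left by $R_t$. With $V=U_k\cdots U_1$,
\[
B_{2k}\cdots B_1=R_t\hat V^TR_\rho\hat V=R_t+E,\qquad E=R_t\big((\cos\rho-1)I+\sin\rho\cdot K_V\big).
\]
The players now apply Kilian's randomization \cite{Kil88}. They replace $B_i$ by $Q_iB_iQ_{i-1}^T$, where $Q_0=Q_{2k}=I$ and the other $Q_i$ are independent public Haar matrices. This preserves the product. Given the $U_i$, it makes $B_1,\dots,B_{2k-1}$ independent and Haar. Adding noise and running the algorithm thus gives a $(p,S)$-protocol that accepts with probability $F(R_t+E)$, given the $U_i$.

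We have $\|E\|_F^2\le2N\rho^2$, and \eqref{eq:haar} gives $\E[E\tr V]=\frac{\sin\rho}NR_tK_I$. By Lemma~\ref{lem:product} and Fact~\ref{fact:smooth},
\[
\frac{\sin\rho}N\left|\frac d{dt}F(R_t)\right|\le n^{-13}+\frac{2N\rho^2}{\delta^2}\le3n^{-13}.
\]
Integrating over $t\in[0,\pi]$ yields $|F(I)-F(-I)|\le6\pi n^{-2}$, a contradiction.
\end{proof}

\begin{remark}[Row-Order Streams]\label{rem:rows}
The same proof applies to the nonsymmetric matrix $(I-\Pi)/2$, each of whose rows depends on a single $B_i$. Its singular values are $|1-\omega|/2$, where $\omega$ ranges over the eigenvalues of $\Pi$. So its nuclear norm is $2N\cot(\pi/(4k))$ for the product $I$, and $2N/\sin(\pi/(4k))$ for the product $-I$. The ratio is at least $1+\pi^2/(32k^2)$. Taking $k=\lfloor1/(4\sqrt\e)\rfloor$ shows that a $(1\pm\e)$-approximation of the nuclear norm needs $\Omega(\e^3n^{2-O(p\sqrt\e)})$ bits, even when the matrix arrives one row at a time.
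\end{remark}

\subsection{A matching algorithm}\label{sec:alg}
In $p$ passes we can compute selected columns of $T_0(A),\dots,T_p(A)$. We combine $\ell$ independent samples of columns to reach degree $p\ell$. This adapts the cycle estimators of \cite{LNW14,KV17}, and parallels the path-stitching algorithm of \cite{AN21}.

Every $T_j$ with $j\le p\ell$ has an expansion
\begin{equation}\label{eq:expand}
T_j=\sum_{r\in\{0,\dots,p\}^\ell}c_{j,r}\,T_{r_1}\cdots T_{r_\ell},\qquad\sum_r|c_{j,r}|\le3^\ell,
\end{equation}
with at most $2^\ell$ nonzero terms. This follows by induction on $\ell$, using $T_0=1$ and the identity $T_j=2T_pT_{j-p}-T_{|j-2p|}$ for $j\ge p$.

\begin{algorithm}[ht]
\caption{Chebyshev Moments from Few Passes}\label{alg:main}
\begin{algorithmic}[1]
\Require A stream for symmetric $A$ with $\|A\|_2\le1$, and integers $p,\ell\ge1$.
\Ensure Estimates of $m_j=\frac1n\tr T_j(A)$ for $j\le p\ell$.
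\State Let $\eta=n^{-1/(2\ell)}$. Draw diagonal matrices $\Xi_1,\dots,\Xi_\ell$ with independent diagonal entries, each equal to $1/\eta$ with probability $\eta$ and to $0$ otherwise.
\State In pass $r=1,\dots,p$, use the three-term recurrence to compute and store $T_r(A)e_x$ for every $x$ at which some $\Xi_a$ is nonzero.
\State Return $\hat m_j=\sum_rc_{j,r}\,\frac1n\tr\big(T_{r_1}(A)\Xi_1\cdots T_{r_\ell}(A)\Xi_\ell\big)$.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:variance}
In exact arithmetic, Algorithm~\ref{alg:main} satisfies $\E(\hat m_j-m_j)^2\le9^\ell n^{-1/2}$.
\end{lemma}
\begin{proof}
Let $B_1,\dots,B_\ell$ have spectral norm at most $1$. The variable $Z=\frac1n\tr(B_1\Xi_1\cdots B_\ell\Xi_\ell)$ has mean $\frac1n\tr(B_1\cdots B_\ell)$. By \eqref{eq:expand} and the triangle inequality in $L^2$, it suffices to show that $\Var Z\le n^{-1/2}$.

Write $\Xi_a=I+\Delta_a$ and expand. The terms are indexed by subsets of $[\ell]$ and are orthogonal in $L^2$. The term for a nonempty set $\{a_1<\dots<a_s\}$ has the form
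\[
\frac1n\sum_{x_1,\dots,x_s}\ \prod_{i=1}^sC_i(x_{i-1},x_i)\,\Delta_{a_i}(x_i,x_i),\qquad x_0=x_s,
\]
where each $C_i$ is a product of some of the $B_a$. These summands are also orthogonal. So the second moment of the term is $n^{-2}(1/\eta-1)^s\tr(\tilde C_1\cdots\tilde C_s)$, where $\tilde C_i$ is the entrywise square of $C_i$. Each $\tilde C_i$ is nonnegative with row sums at most $1$, so the trace is at most $n$. Summing over subsets gives $\Var Z\le\eta^{-\ell}/n=n^{-1/2}$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:sde}]
Let $\ell=\lceil2c'/(p\e)\rceil=O(1/(p\e))$, with $c'$ from Fact~\ref{fact:recover}, and take $c\le1/8$. If $n$ is bounded or $3^\ell>n^{1/16}$, then $n^{p\e}=O(1)$. If $\e<n^{-1/8}$, then $\e^{-1}n^{-cp\e}\ge1$. In these cases we can afford to store $A$.

Otherwise, run Algorithm~\ref{alg:main}, and abort if more than $10\ell\eta n$ columns are sampled. This happens with probability at most $0.1$. By Lemma~\ref{lem:variance} and Markov's inequality, with probability at least $0.9$ the estimates satisfy the hypothesis of Fact~\ref{fact:recover} with $k=p\ell$ and $\Gamma=O(n^{-3/16})$. For large $n$, the error is then at most $\e/2+O(n^{-3/16})\le\e$.

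Multiplying a stored vector by $A$ is linear in the updates, so it takes one pass and can be done exactly with $O(\log n)$-bit numbers. After each pass, round the new vectors to multiples of $n^{-20}$. After $i$ further steps of the recurrence, a rounding error has been multiplied by the degree-$i$ Chebyshev polynomial of the second kind in $A$, whose norm is at most $i+1$. Each stored block of columns therefore has error $O(p^2n^{-19})$ in spectral norm. Since $p\le n^{1/8}$, this changes each $\hat m_j$ by $O(3^\ell\eta^{-\ell}\ell p^2n^{-19})=O(n^{-17})$, which is negligible. The memory is $O(p\ell\eta n^2\log n)=O(\e^{-1}n^{2-1/(2\ell)}\log n)$ bits, as required.
\end{proof}

\section{Schatten Norms}
To apply Theorem~\ref{thm:main}, we need two distributions with matching moments and very different values of $\E|x|^q$. As in \cite{Yan26}, we arrange for a single atom to dominate this expectation.

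\begin{proof}[Proof of Theorem~\ref{thm:schatten}]
All implicit constants in this proof depend only on $q$. Let $s=q/2$ and $r=\lfloor s\rfloor$, so that $r<s<r+1$. Let $k=\lceil p\log n\rceil$, and let $B\ge2$ be a parameter. Define
\[
\mathcal Y=\{0\}\cup\{B^{-i}:i\in[r+1]\}\cup\{j^2:j\in[k]\},\qquad w_y=\frac{(k!)^2}{\prod_{y'\in\mathcal Y\setminus\{y\}}(y-y')}.
\]
By \eqref{eq:dd}, $\sum_yw_yy^m=0$ for $0\le m\le k$. We estimate the weights at the three kinds of nodes.

\begin{enumerate}
\item Let $y=B^{-i}$. Then $\prod_{j\le k}(1-y/j^2)\in[1/6,1]$, and $|y-B^{-l}|=\Theta(B^{-\min(i,l)})$ for $l\ne i$. So $|w_y|=\Theta(B^{g(i)})$, where $g(i)=\sum_{l=1}^{r+1}\min(i,l)$. We have $g(1)=r+1$ and $g(i+1)-g(i)\le r$. Hence $|w_y|y^s$ is $\Theta(B^{r+1-s})$ for $i=1$, and is $O(B^{r+1-s}B^{-(s-r)})$ for $i\ge2$.
\item Let $y=j^2$. Then
\[
\prod_{l\in[k]\setminus\{j\}}|j^2-l^2|=\frac{(k-j)!\,(k+j)!}{2j^2}\ge\frac{(k!)^2}{2j^2}.
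\]
Each of the other $r+2$ nodes is at distance at least $j^2/2$ from $y$. So $|w_y|=O(j^{-2(r+1)})$ and $|w_y|y^s=O(1)$.
\item Finally, $|w_0|=B^{(r+1)(r+2)/2}$.
\end{enumerate}
In particular, $Z=\sum_y|w_y|\le B^{O(1)}$.

Split $\mathcal Y$ into two parts according to the sign of $w_y$. The masses $2|w_y|/Z$ form a probability distribution on each part. Let $\mu$ be the law of $\pm\sqrt y/k$, with a uniform sign, when $y$ is drawn from the part containing $1/B$. Define $\nu$ in the same way from the other part. Both are supported on $[-1,1]$. Their odd moments vanish, and their even moments agree up to order $2k$. Writing $a=\int|x|^qd\mu$, our estimates give
\[
a\ge(Bk)^{-O(1)},\qquad\int|x|^qd\nu=O\big(B^{-(s-r)}+kB^{-(r+1-s)}\big)\cdot a .
\]
Choose $B=(\alpha k)^{O(1)}$ so that the last expression is at most $b:=a/(8\alpha^{2q})$.

If two distributions on $[-1,1]$ are within $\zeta$ in $W_1$, their values of $\E|x|^q$ differ by at most $\max\{q\zeta,\zeta^q\}$. For $q\ge1$ this is the Lipschitz bound. For $q<1$ it follows from $\big||x|^q-|y|^q\big|\le|x-y|^q$ and Jensen's inequality. Choose $\zeta=(\alpha k)^{-O(1)}$ so that this difference is at most $b$.

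Now let $\|A\|_2\le1$. If $W_1(\mu_A,\mu)\le\zeta$, then $\frac1n\|A\|_{S_q}^q\ge a-b$. If $W_1(\mu_A,\nu)\le\zeta$, then $\frac1n\|A\|_{S_q}^q\le2b$. The norms in these two cases differ by a factor greater than $\alpha^2$, so an $\alpha$-approximation distinguishes them. Since $n^{180p/k}\le e^{180}$, Theorem~\ref{thm:main} gives $S\ge n^2/(\alpha k)^{O(1)}$.
\end{proof}

\section{Spectral Sums}
For a general function, the two distributions come from the duality between polynomial approximation and moment matching.

\begin{proof}[Proof of Theorem~\ref{thm:sums}]
Let $k=d-1\ge d/2$. In the uniform norm, $f$ is at distance greater than $2\e$ from the polynomials of degree at most $k$. By the Hahn--Banach and Riesz theorems, there is a signed measure $\sigma$ on $[-1,1]$ of total variation $1$ that annihilates these polynomials and has $\int f\,d\sigma>2\e$. Its positive and negative parts each have mass $1/2$. So $\mu=2\sigma_+$ and $\nu=2\sigma_-$ are distributions with the same first $k$ moments, and $\int f\,d\mu-\int f\,d\nu>4\e$.

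Let $\zeta=\e/\Lambda$. If $W_1(\mu_A,\mu)\le\zeta$, then a correct estimate of $\frac1n\tr f(A)$ is at least $\int f\,d\mu-2\e$. If $W_1(\mu_A,\nu)\le\zeta$, then it is at most $\int f\,d\nu+2\e$. These ranges are disjoint, so Theorem~\ref{thm:main} applies and gives the stated bound.
\end{proof}

\appendix

\section{Moment Matching with Equal Weights}\label{app:lists}
We discretize by quantiles, then cancel the resulting moment errors with perturbed Chebyshev nodes.

\begin{lemma}\label{lem:nodes}
Let $\beta_1,\dots,\beta_k\in\R$ satisfy $\sum_j|\beta_j|/j\le1/3$. There are $x_0,\dots,x_k\in[-1,1]$ with $\sum_iT_j(x_i)=\beta_j$ for all $j\in[k]$.
\end{lemma}
\begin{proof}
Write $h(z)=\exp(-2\sum_{j\le k}\beta_jz^j/j)=\sum_{j\ge0}h_jz^j$. Then $h_0=1$ and $\sum_{j\ge1}|h_j|\le e^{2/3}-1<1$. So $R=\sum_{j=0}^kh_jT_{k+1-j}$ alternates in sign at the $k+2$ extrema of $T_{k+1}$ in $[-1,1]$. It follows that $R(x)=2^k\prod_{i=0}^k(x-x_i)$ with every $x_i\in(-1,1)$. Substituting $x=(z+z^{-1})/2$ and multiplying by $2z^{k+1}$ gives
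\[
\prod_{i=0}^k(1-2x_iz+z^2)=\sum_{j=0}^kh_j(z^j+z^{2k+2-j})\equiv h(z)\pmod{z^{k+1}}.
\]
Now take logarithms and compare coefficients, using $\log(1-2xz+z^2)=-2\sum_{j\ge1}T_j(x)z^j/j$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lists}]
Let $L_0=\lceil50k^2/\zeta\rceil$. For $i\in[L_0]$, let $a_i$ and $b_i$ be the $(i-\frac12)/L_0$ quantiles of $\mu$ and $\nu$. The empirical distribution functions of these lists are uniformly within $1/(2L_0)$ of those of $\mu$ and $\nu$. So the corresponding $W_1$ distances are at most $1/L_0$.

The total variation of $T_j$ on $[-1,1]$ is $2j$. Integration by parts gives $|\sum_iT_j(a_i)-L_0\int T_j\,d\mu|\le j$, and likewise for the $b_i$ and $\nu$. Hence, for $j\in[k]$,
\[
\beta_j:=\frac1{6k}\sum_i\big(T_j(a_i)-T_j(b_i)\big)\qquad\text{satisfies}\qquad|\beta_j|\le\frac j{3k}.
\]
Append to $(b_i)$ a total of $6k$ copies of the points that Lemma~\ref{lem:nodes} gives for $\beta$. Append to $(a_i)$ a total of $6k$ copies of the points that it gives for the zero vector. The two resulting lists are $k$-matched, and their length is $L=L_0+6k(k+1)\le63k^2/\zeta$. Their distances to $\mu$ and $\nu$ are at most $1/L_0+12k(k+1)/L\le25k^2/L_0\le\zeta/2$.
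\end{proof}

\section{Entropy and Means on the Orthogonal Group}\label{app:entropy}
\begin{proof}[Proof of Fact~\ref{fact:entropy}]
Let $G$ be an $N\times N$ matrix of independent standard Gaussians, with polar decomposition $G=UP$. Then $U$ is Haar and independent of $P$. By rotational invariance, $\E P=\kappa I$, where $\kappa=\E\sigma$ for a uniformly chosen singular value $\sigma$ of $G$. We have $\E\sigma^2=N$ and $\E\sigma^4=N(2N+1)\le3N^2$. H\"older's inequality then gives $\kappa^2\ge(\E\sigma^2)^3/\E\sigma^4\ge N/3$.

Since $\E[G\mid U]=\kappa U$, Jensen's inequality gives, for every matrix $B$,
\[
\E\,e^{\langle B,U\rangle}\le\E\,e^{\langle B,G\rangle/\kappa}\le\exp\Big(\frac{3\|B\|_F^2}{2N}\Big).
\]
By the variational formula for relative entropy, $D(\pi)\ge\langle B,M(\pi)\rangle-3\|B\|_F^2/(2N)$. Taking $B=NM(\pi)/3$ completes the proof.
\end{proof}

\end{document}
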